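\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Higher order Ornstein--Uhlenbeck equations]{Higher order
Ornstein--Uhlenbeck equations,\\ Gaussian localization and Rayleigh's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator $(-\Delta+x\cdot\nabla)^s$, $s>1$, on functions that vanish
outside a set $\Omega\subset\R^n$. When $1<s\le2$, and when $s$ is any larger integer,
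we prove that half-spaces are the only minimizers of the first eigenvalue among sets
of given Gaussian measure, in every dimension. The case $s=2$ is the Gaussian form of
Rayleigh's conjecture for the clamped plate, which was known up to a constant factor.
The proof replaces rearrangements by a decomposition of the Gaussian measure into one
dimensional Gaussians. We deduce a Saint-Venant inequality, estimates for solutions
with best constants, and sharp Gaussian Sobolev inequalities of every real order
larger than one.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to obtain sharp comparisons with half-spaces for powers
$s>1$ of the Ornstein--Uhlenbeck (OU) operator
$$\cL=-\Delta+x\cdot\nabla .$$
The problems we have in mind are
\begin{equation}\label{problem}
\begin{cases}
\cL^su=f,&\hbox{in}~\Omega,\\
u=0,&\hbox{in}~\R^n\setminus\Omega,
\end{cases}
\end{equation}
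where $0<\gamma(\Omega)<1$, $\gamma$ is the standard Gaussian measure, and the power is
taken in $L^2(\R^n,\gamma)$. If $s=m$ is an integer and $\Omega$ is smooth, the exterior
condition says that $u$ and its derivatives up to order $m-1$ vanish on $\partial\Omega$.
In particular, $s=2$ describes a clamped plate in Gauss space. The size of the solutions
is governed by the numbers
\begin{equation}\label{Lambda}
\Lambda_{s,q}(\Omega)=\inf\bigg\{\frac{\|\cL^{s/2}u\|_{L^2(\gamma)}^2}{\|u\|_{L^q(\gamma)}^2}:
u\not\equiv0,~u=0~\hbox{a.e. in}~\R^n\setminus\Omega\bigg\},\qquad1\le q\le2 .
\end{equation}
For $q=2$ this is the first eigenvalue, while $q=1$ measures the response to bounded loads.

For $s\le1$ such questions are answered by Gaussian symmetrization. The Faber--Krahn
inequality for $\cL$ goes back to Ehrhard \cite{Ehrhard}, see also Borell \cite{Borell},
and the pointwise comparison of solutions is in \cite{BBMP}. Feo, Stinga and Volzone
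\cite{FSV}, whose work is our starting point, proved a mass concentration comparison for
the spectral powers $0<s<1$ of the Dirichlet OU operator. They used it to estimate
solutions by half-space solutions. Later refinements, such as \cite{CCLP,CFMW,SWZ},
concern second order operators.

When $s>1$ this method breaks down for \eqref{problem}. The rearrangement of a smooth
function need not have two derivatives in $L^2$, and maximum principles fail in general for
higher order Dirichlet problems (see \cite{AJS} for fractional orders in the Euclidean
setting). Spectral powers of the Dirichlet operator do not present this difficulty: for
$s=2$ they describe the hinged plate, which splits into two second order problems.

The classical instance of the difficulty is Rayleigh's conjecture that the ball minimizes
the fundamental tone of a clamped plate. Building on Talenti \cite{Talenti}, Nadirashvili
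\cite{Nadirashvili} proved it in dimension two, and Ashbaugh and Benguria \cite{AB} in
dimensions two and three. Their method rearranges the positive and negative parts of the
eigenfunction separately, and it loses a constant in higher dimensions \cite{AL}.
Restrictions on the dimension also appear under positive Ricci curvature \cite{Kristaly}.
The Gaussian form of the conjecture was studied by Chasman and Langford \cite{CL}, and
theirs is the closest earlier result. Let $\Omega^\star$ be a half-space with
$\gamma(\Omega^\star)=\gamma(\Omega)=V$. They proved that the clamped eigenvalue of $\Omega$
is at least $C_V$ times that of $\Omega^\star$, and found numerically that $C_V\geq0.91$.

Our main result, Theorem \ref{main}, gives the constant $1$, and not only for plates.
In every dimension and for all $1\le q\le2$ we prove that
\begin{equation}\label{intro}
\Lambda_{s,q}(\Omega)\geq\Lambda_{s,q}(\Omega^\star),
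\qquad\hbox{if}~1<s\le2~\hbox{or}~s\in\{3,4,\dots\},
\end{equation}
with equality only for half-spaces. No regularity of $\Omega$ and no sign condition on the
extremal functions is assumed. For noninteger $s>2$ we reduce \eqref{intro} to dimension
one but do not settle it. At those orders we prove the sharp inequality for an equivalent
norm, see Theorem \ref{sobolev}.

The proof has two parts. First we write $\gamma$ as an average of one dimensional
Gaussian measures of variance at most one, each of which gives mass $V$ to $\Omega$. This
reduces the problem to the line. It is a localization in the spirit of Lov\'asz and
Simonovits \cite{LS}, which Bobkov \cite{Bobkov} applied to Gaussian isoperimetry. Here it
is important that the pieces are exact Gaussians, and we construct them by a discrete form
of Eldan's stochastic localization \cite{Eldan}. The idea of steering that process so as to
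preserve a constraint is found in Klartag's paper \cite{Klartag}.

The problem on the line is still out of reach of rearrangements, so in the second part we
add a dimension back. By the first part, an optimal configuration on the line remains
optimal in the plane. There its boundary consists of parallel lines, which can be rotated
against each other. We show that such a tilt lowers the energy. For integer $s$ this rules
out bounded intervals. For $1<s<2$ it rules out gaps in a relaxed problem, and a single
interval is then compared with a half-line by interpolation. Rigid motions have been used
as test variations for the Gaussian perimeter in \cite{MR,BBJ}.

Section \ref{sec:prelim} fixes the functional setting and proves the localization lemma.
Section \ref{sec:comparison} contains the proof of \eqref{intro}. In Section
\ref{sec:regularity} we derive the estimates for \eqref{problem}, the Sobolev inequalities,
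and an extension to uniformly log-concave measures. A second variation is computed in the
Appendix.

\section{Preliminaries, functional setting, and the localization lemma}\label{sec:prelim}

We first describe the energies attached to \eqref{problem}. Then we collect two facts about
intervals and prove the localization lemma.

\subsection{Gaussian analysis and the OU semigroup}

We write $\gamma$ for the standard Gaussian measure in any dimension, and $\|\cdot\|_p$ for
the norm of $L^p(\gamma)$. On the line $\varphi$ is its density and
$\Phi(t)=\gamma((t,\infty))$. Throughout the paper
$$0<V<1,\qquad a=\Phi^{-1}(V),\qquad\Omega^\star=\{x_1>a\},$$
and $1\le q\le2$ unless otherwise stated.

Let $\Pi_k$ be the projection onto the eigenspace of $\cL$ with eigenvalue $k$, which is
spanned by the Hermite polynomials of degree $k$. For $s>0$ set
$$\cE_s(u)=\|\cL^{s/2}u\|_2^2=\sum_{k\geq1}k^s\|\Pi_ku\|_2^2,\qquad
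H^s=H^s(\R^n,\gamma)=\{u\in L^2(\gamma):\cE_s(u)<\infty\}.$$
The embedding of $H^s$ in $L^2(\gamma)$ is compact. From $\partial_i\cL=(\cL+1)\partial_i$ we get
$$\|D^ju\|_2^2=\sum_kk(k-1)\cdots(k-j+1)\|\Pi_ku\|_2^2,$$
where tensors carry the Hilbert--Schmidt norm. Hence, for an integer $m\geq1$,
\begin{equation}\label{stirling}
\cE_m(u)=\sum_{j=1}^mS(m,j)\|D^ju\|_2^2 .
\end{equation}
The coefficients are the Stirling numbers of the second kind. They are positive and $S(m,m)=1$.

For $0<\sigma<1$ and a scalar or tensor valued $w$, put $\cN(w)=\|(\cL+1)^{\sigma/2}w\|_2^2$. Then
\begin{equation}\label{EN}
\cE_{1+\sigma}(u)=\cN(\nabla u).
\end{equation}
Let $M_t>0$ be the Mehler kernel of $e^{-t\cL}$ and $c_\sigma=\sigma/\Gamma(1-\sigma)$. The identity
\begin{equation}\label{subord}
r^\sigma=c_\sigma\int_0^\infty(1-e^{-r\tau})\,\frac{d\tau}{\tau^{1+\sigma}},\qquad r>0,
\end{equation}
gives
\begin{equation}\label{kernel}
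\cN(w)=\|w\|_2^2+\frac12\iint|w(x)-w(y)|^2K(x,y)\,d\gamma(x)\,d\gamma(y),
\end{equation}
where $K=c_\sigma\int_0^\infty e^{-\tau}M_\tau\,\tau^{-1-\sigma}d\tau>0$. In particular
$\cN(|w|)\le\cN(w)$, with equality only if $w=|w|e$ for a constant unit vector or tensor $e$.

We shall use two standard inequalities. The first is the Davies--Gaffney estimate
\cite{Davies}: if $w_1,w_2$ are supported at distance $d$ from each other, then
\begin{equation}\label{gaffney}
|\langle w_1,e^{-\tau\cL}w_2\rangle|\le e^{-d^2/(4\tau)}\|w_1\|_2\|w_2\|_2 .
\end{equation}
The second is the Heinz inequality \cite{Kato}.

\begin{lemma}[Interpolation]\label{heinz}
Let $A_1,A_2\geq I$ be self-adjoint operators on two Hilbert spaces. Let $R$ be a linear
contraction from the first space to the second, such that
$\|A_2^{1/2}Rf\|\le\|A_1^{1/2}f\|$ for all $f\in\operatorname{Dom}(A_1^{1/2})$. Then
$\|A_2^{\sigma/2}Rf\|\le\|A_1^{\sigma/2}f\|$ for all $0<\sigma<1$ and
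$f\in\operatorname{Dom}(A_1^{\sigma/2})$.
\end{lemma}

\subsection{The higher order Dirichlet problem}

For a Borel set $\Omega$ with $\gamma(\Omega)\le V$, let $\widetilde H^s(\Omega)$ be the
space of those $u\in H^s$ that vanish a.e.\ outside $\Omega$. For such $u$ we have
$(\int u\,d\gamma)^2\le V\|u\|_2^2$, and therefore
\begin{equation}\label{poincare}
(1-V)\|u\|_2^2\le\cE_s(u).
\end{equation}

\begin{definition}[Weak solution]
Let $f\in L^2(\Omega,\gamma)$. The weak solution to \eqref{problem} is the unique
$u\in\widetilde H^s(\Omega)$ such that $\cE_s(u,\zeta)=\int_\Omega f\zeta\,d\gamma$ for all
$\zeta\in\widetilde H^s(\Omega)$. Here $\cE_s(\cdot,\cdot)$ is the bilinear form of $\cE_s$.
\end{definition}

By \eqref{poincare} and compactness, the infimum in \eqref{Lambda} is positive, and it is
attained unless $\widetilde H^s(\Omega)=\{0\}$. If $u$ is a minimizer with $\|u\|_q=1$ and
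$h=|u|^{q-1}\operatorname{sign}u$, then
\begin{equation}\label{EL}
\cL^su=\Lambda_{s,q}(\Omega)\,h\qquad\hbox{weakly in}~\Omega.
\end{equation}
This includes $q=1$, because
$\cE_s(u+t\zeta)\geq\Lambda_{s,q}(\Omega)(1+t\int h\zeta\,d\gamma)^2$ with equality at $t=0$.
The value for the half-line in dimension one will be denoted by
$$\lambda_{s,q}(V)=\Lambda_{s,q}\big((a,\infty)\big).$$

\begin{remark}
For open $\Omega$ one often uses the closure of $C_c^\infty(\Omega)$ in $H^s$. This space is
contained in $\widetilde H^s(\Omega)$. For a half-space the two coincide, by truncation,
translation and mollification. Hence \eqref{intro} implies the same inequality for that definition.
\end{remark}

\subsection{Two facts about intervals}

\begin{lemma}[Cutting an interval]\label{cut}
Let $J$ be an open interval with $0<\gamma(J)\le V$. There are one or two $1$-Lipschitz maps
$T_i:\R\to\R$ and weights $p_i>0$ such that $T_i(a)\in\partial J$ and
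$$\sum_ip_i\,(T_i)_\#\big(\gamma|_{(a,\infty)}\big)=\gamma|_J .$$
If $\gamma(J)=V$, then also $\sum_ip_i(T_i)_\#\gamma=\gamma$, and $T_i(z)\notin J$ for $z\le a$.
\end{lemma}

\begin{proof}
Consider an interval of measure $p$ and the increasing map $T$ that carries $\gamma$ to its
normalized restriction to that interval. Then $\Phi\circ T=r+p\Phi$ for some $0\le r\le1-p$.
The function $I=\varphi\circ\Phi^{-1}$ is concave and nonnegative on $[0,1]$, so
$T'=pI(\Phi)/I(r+p\Phi)\le1$. The decreasing map $z\mapsto T(-z)$ is $1$-Lipschitz as well.

Let $J=(c,d)$ be bounded and $v=\gamma(J)$. By continuity there is $x_0\in J$ with
$\gamma((c,x_0))=v\gamma((-\infty,x_0))$, and then $\gamma((x_0,d))=v\gamma((x_0,\infty))$.
Put $p_1=\gamma((c,x_0))/V$ and $p_2=\gamma((x_0,d))/V$. Let $T_1$ be the increasing map onto
the interval of measure $p_1$ with right endpoint $x_0$. Let $T_2$ be the decreasing map onto
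the interval of measure $p_2$ with left endpoint $x_0$. These intervals exist since $v\le V$,
and they are complementary half-lines if $v=V$. We have $T_1(a)=c$ and $T_2(a)=d$, and the
assertions follow. If $J=(c,\infty)$ use only $T_1$, with $x_0=\infty$. The case
$J=(-\infty,d)$ is symmetric.
\end{proof}

On the line, $\cL$ and $\cL+1$ annihilate the positive functions $1$ and $e^{x^2/2}$. Hence
each of them, and each of their powers, is a product of real first order operators. Such a
product is \emph{disconjugate}: if its order is $2m$, a nonzero element of its kernel has at
most $2m-1$ zeros, counted with multiplicity. For a disconjugate operator on $[c,d]$ with
leading term $(-1)^m\partial^{2m}$, the Green function $G$ with $m$ vanishing conditions at
each endpoint has a known sign. Namely, $G(x,t)/\big((x-c)^m(d-x)^m\big)$ extends continuously
in $x$ to a positive function on $[c,d]\times(c,d)$, see \cite[Chapter 3]{Coppel}.

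\begin{lemma}[Positivity on a bounded interval]\label{positivity}
Let $J=(c,d)$ be bounded, $m\geq2$, and let $A$ be $\cL^m$ or $(\cL+1)^m$. Given $h\in L^1(J)$
and $\alpha,\beta\in\R$, there is a unique $f\in W^{2m,1}(J)$ with $Af=h$ and
$$f^{(j)}(c)=f^{(j)}(d)=0~~(j\le m-2),\qquad f^{(m-1)}(c)=\alpha,\qquad(-1)^{m-1}f^{(m-1)}(d)=\beta.$$
If $h,\alpha,\beta$ are nonnegative and not all zero, then $f\geq C(x-c)^m(d-x)^m$ for some $C>0$.
\end{lemma}

\begin{proof}
Disconjugacy gives uniqueness, hence existence. Write $f=Gh+\alpha f_c+\beta f_d$, where $f_c$
and $f_d$ solve the homogeneous equation. Each of these has $2m-1$ prescribed zeros at the
endpoints, so it has no others. Thus both satisfy the stated lower bound. So does $Gh$ if
$h\not\equiv0$.
\end{proof}

\subsection{The localization lemma}

\begin{lemma}[Gaussian localization]\label{needles}
Let $E\subset\R^n$ be a Borel set. There is a random affine map $\ell:\R\to\R^n$,
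$\ell(z)=b+z\xi$, with $|\xi|\le1$, such that
$$\E\,[\ell_\#\gamma]=\gamma\qquad\hbox{and}\qquad\gamma\big(\ell^{-1}(E)\big)=\gamma(E)
\quad\hbox{almost surely}.$$
\end{lemma}

\begin{proof}
We may assume $n\geq2$. Denote by $\gamma_{b,\Sigma}$ the Gaussian measure with mean $b$ and
covariance $\Sigma$, and by $\rho(\Sigma)$ the second largest eigenvalue of $\Sigma$. Fix
$N\geq2$, put $\delta=N^{-2/3}$, and let $g_0,g_1,\dots$ be independent standard Gaussian variables.

Start from $(b_0,\Sigma_0)=(0,I)$. Given $(b_k,\Sigma_k)$, let $A=\Sigma_k^{1/2}$ and
$F(x)=1_E(b_k+Ax)$. Choose measurably a unit vector $\theta$ such that
$$\int(x\cdot\theta)F(x)\,d\gamma(x)=0,\qquad|A\theta|^2\geq\rho(\Sigma_k).$$
There is one in the span of two leading eigenvectors of $\Sigma_k$. Set
$$b_{k+1}=b_k+\sqrt\delta\,g_kA\theta,\qquad\Sigma_{k+1}=A(I-\delta\,\theta\otimes\theta)A .$$
The average of $\gamma_{b_{k+1},\Sigma_{k+1}}$ over $g_k$ is $\gamma_{b_k,\Sigma_k}$. Hence
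$\E\gamma_{b_N,\Sigma_N}=\gamma$, and $Y_k=\gamma_{b_k,\Sigma_k}(E)$ is a martingale.

Expand the conditional expectation of $F$ given $x\cdot\theta$ as $\sum_jF_jH_j(x\cdot\theta)$,
where $H_j$ are the orthonormal Hermite polynomials. Mehler's formula gives
$Y_{k+1}=\sum_j\delta^{j/2}F_jH_j(g_k)$. Here $F_0=Y_k$, $F_1=0$ and $\sum_jF_j^2\le1$. So each
increment has variance at most $\delta^2$, and
\begin{equation}\label{loc1}
\E\,|Y_N-\gamma(E)|^2\le N\delta^2=N^{-1/3}.
\end{equation}
The matrices $\Sigma_k$ decrease, and step $k$ lowers the trace by
$\delta|A\theta|^2\geq\delta\rho(\Sigma_N)$. Therefore
\begin{equation}\label{loc2}
\rho(\Sigma_N)\le n/(N\delta)=nN^{-1/3}.
\end{equation}

Since $\E|b_N|^2\le n$ and $0\le\Sigma_N\le I$, along a subsequence $(b_N,\Sigma_N)$ converges
in law to some $(b,\Sigma)$. By \eqref{loc2}, $\Sigma=\xi\otimes\xi$ with $|\xi|\le1$. For
bounded continuous $h$, the integral $\int h\,d\gamma_{b,\Sigma}$ is a bounded continuous
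function of $(b,\Sigma)$. Thus $\E\gamma_{b,\Sigma}=\gamma$. Finally, take such an $h$ with
$\|h-1_E\|_1\le\eta$. By \eqref{loc1},
$$\E\,|\gamma_{b,\Sigma}(E)-\gamma(E)|\le\eta+\lim_N\E\,\Big|\int h\,d\gamma_{b_N,\Sigma_N}-\gamma(E)\Big|\le2\eta .$$
As $\eta$ is arbitrary and $\gamma_{b,\Sigma}=\ell_\#\gamma$, the lemma is proved.
\end{proof}

Note that a property which holds a.e.\ in $\R^n$ holds, almost surely, at $\ell(z)$ for a.e.\ $z$.

\begin{corollary}[Restriction to lines]\label{restrict}
Let $\ell$ be as above, $s\geq1$, $u\in H^s$ and $w\in H^\sigma$. Almost surely
$(u\circ\ell)^{(j)}=(D^ju\circ\ell)[\xi,\dots,\xi]$ for $j\le s$. Moreover,
$$\E\,\|u\circ\ell\|_q^2\geq\|u\|_q^2,\qquad\E\,\cE_s(u\circ\ell)\le\cE_s(u),\qquad
\E\,\cN(w\circ\ell)\le\cN(w).$$
\end{corollary}

\begin{proof}
The formula for the derivatives holds for polynomials and extends by density. The first
inequality is Jensen's, since $\E\|u\circ\ell\|_q^q=\|u\|_q^q$ and $q\le2$. The second follows
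from \eqref{stirling} when $s$ is an integer. For $s=m+\sigma$, apply Lemma \ref{heinz} to
$f\mapsto\cL^{m/2}[(\cL^{-m/2}f)\circ\ell]$ between the spaces of functions with mean zero,
where $\cL\geq I$. The third is Lemma \ref{heinz} for $w\mapsto w\circ\ell$ and the operator $\cL+1$.
\end{proof}

\section{The comparison result}\label{sec:comparison}

We can now state and prove the main result.

\begin{theorem}[Comparison with half-spaces]\label{main}
Let $n\geq1$ and $1\le q\le2$. Assume that $1<s\le2$ or that $s\geq3$ is an integer. If
$u\in H^s(\R^n,\gamma)$ and $\gamma(\{u\neq0\})\le V$, then
\begin{equation}\label{mainineq}
\cE_s(u)\geq\lambda_{s,q}(V)\,\|u\|_q^2 .
\end{equation}
If equality holds and $u\not\equiv0$, then $u$ depends only on $x\cdot e$ for some unit vector
$e$, and $\{u\neq0\}=\{x\cdot e>a\}$ up to a null set. Consequently, if $\gamma(\Omega)=V$, then
$$\Lambda_{s,q}(\Omega)\geq\Lambda_{s,q}(\Omega^\star)=\lambda_{s,q}(V),$$
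with equality if and only if $\Omega$ is a half-space up to a null set.
\end{theorem}

The last assertion follows from the previous ones, because \eqref{Lambda} is attained and
functions of $x_1$ are admissible in $\Omega^\star$. We treat the local and the nonlocal cases
separately.

\subsection{Integer orders}

Here $s=m\geq2$ and $\lambda(V)=\lambda_{m,q}(V)$.

\begin{proposition}[Intervals]\label{interval}
If $u\in H^m(\R,\gamma)$ vanishes outside an interval of measure at most $V$, then
\eqref{mainineq} holds. The inequality is strict if the interval is bounded and $u\not\equiv0$.
\end{proposition}

\begin{proof}
Let $\mu$ be the infimum of $\cE_m(u)/\|u\|_q^2$ over all these functions. It is attained, by
compactness and since the endpoints subconverge in $[-\infty,\infty]$. The preimage of a convex
set under an affine map $\ell$ is an interval. Hence Lemma \ref{needles} and Corollary
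\ref{restrict} give
\begin{equation}\label{convex}
\cE_m(U)\geq\mu\|U\|_q^2
\end{equation}
for every $U\in H^m(\R^2,\gamma)$ that vanishes outside a convex set of measure at most $V$.
It suffices to show that no minimizer vanishes outside a bounded interval $J=(c,d)$ with
$\gamma(J)\le V$. Suppose that $u$ is such a minimizer, with $\|u\|_q=1$.

\smallskip\noindent\textbf{Step 1. The sign of $u$.}
By \eqref{EL}, $u=\mu Gh$, where $G$ is the Green operator of $\cL^m$ on $J$ and
$h=|u|^{q-1}\operatorname{sign}u$. If $h$ changes sign, then $\bar u=\mu G|h|>|u|$ in $J$. Then
$\|\bar u\|_q>1$ and
$$\cE_m(\bar u)=\mu\int|h|\bar u\,d\gamma\le\mu\|\bar u\|_q<\mu\|\bar u\|_q^2,$$
which is impossible. So we may assume $u\geq0$. By Lemma \ref{positivity}, $u$ is comparable to
$(x-c)^m(d-x)^m$. Thus $u\in C^\infty(J)\cap C^{2m}(\overline J)$ solves $\cL^mu=\mu u^{q-1}$, and
\begin{equation}\label{hopf}
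u^{(m)}(c)>0,\qquad(-1)^mu^{(m)}(d)>0 .
\end{equation}
Differentiating the equation, we get
\begin{equation}\label{linearized}
Pu'=\omega u',\qquad\hbox{where}\quad P=(\cL+1)^m,\quad\omega=\mu(q-1)u^{q-2}\geq0 .
\end{equation}
Observe that $\omega u'\in L^1(J)$ and $\omega\le C\operatorname{dist}(\cdot,\partial J)^{-m}$.

\smallskip\noindent\textbf{Step 2. Tilting one side of the strip.}
The bilinear form of $P-\omega$ on $J$ is
\begin{equation}\label{B}
B(f,g)=\sum_{j=0}^mS(m+1,j+1)\int_Jf^{(j)}g^{(j)}\,d\gamma-\int_J\omega fg\,d\gamma .
\end{equation}
Fix a smooth function $\chi$ equal to $0$ near $(-\infty,c]$ and to $1$ near $[d,\infty)$. Put
$u_2=\chi u$ and $u_1=u-u_2$. We regard $u_1$ and $u_2$ as functions on the plane, rotate $u_2$
by a small angle, and add a correction $\zeta\in C_c^\infty(J)$. This is carried out in Lemma
\ref{tilt}, which together with \eqref{convex} gives
\begin{equation}\label{stable}
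B(u_1'-\zeta,\,u_2'+\zeta)\le0 .
\end{equation}
By density \eqref{stable} holds for all $\zeta\in H_0^m(J)$. The term with $\omega$ passes to the
limit because $|u_i'|$ and $|\zeta|/\|\zeta\|_{H^m(J)}$ are bounded by
$C\operatorname{dist}(\cdot,\partial J)^{m-1}$.

\smallskip\noindent\textbf{Step 3. The choice of $\zeta$.}
Let $f_\pm$ solve $Pf_\pm=\omega\,(u')_\pm$ in $J$, with the following data for the derivatives
of order at most $m-1$. Those of $f_+$ agree with those of $u'$ at $c$ and vanish at $d$. Those of
$f_-$ vanish at $c$ and agree with those of $-u'$ at $d$. By \eqref{hopf}, \eqref{linearized} and
Lemma \ref{positivity},
$$u'=f_+-f_-,\qquad f_\pm>0,\qquad(-1)^mf_+^{(m)}(d)>0,\qquad(-1)^{m-1}f_-^{(m-1)}(d)>0 .$$
In particular $f_+\geq(u')_+$. The function $\zeta=u_1'-f_+$ belongs to $H_0^m(J)$, and for it
\eqref{stable} reads $B(f_+,f_-)\geq0$. Now integrate by parts, moving all derivatives from $f_-$
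to $f_+$. Only one boundary term survives, and
$$B(f_+,f_-)=\int_J\omega\big((u')_+-f_+\big)f_-\,d\gamma+\varphi(d)\,f_+^{(m)}(d)\,f_-^{(m-1)}(d)<0 .$$
This is a contradiction.
\end{proof}

To add up several intervals we need to know how $\lambda$ depends on the measure.

\begin{lemma}[Comparison of half-lines]\label{halflines}
If $0<v<V$, then $\lambda(v)>(V/v)^{2/q-1}\lambda(V)$.
\end{lemma}

\begin{proof}
Let $a'=\Phi^{-1}(v)>a$, and let $u$ be a minimizer on $(a',\infty)$ with $\|u\|_q=1$. Let $X_t$
be a standard Brownian motion and
$$\tau=\min\big\{1,\ \inf\{t\in[0,1]:X_t+a\sqrt{1-t}=a'\}\big\}.$$
Then $\tau>0$, and $X_1>a'$ implies $\tau<1$. On $\{\tau<1\}$, the law of $X_1$ given the path up
to time $\tau$ is the image of $\gamma$ under $z\mapsto X_\tau+z\sqrt{1-\tau}$. This map sends $a$
to $a'$. Hence $\mathbb P(\tau<1)=v/V$, and $u_\tau(z)=u(X_\tau+z\sqrt{1-\tau})$ vanishes for
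$z\le a$. Using \eqref{stirling} with $\tau>0$, and then H\"older's inequality with
$\E[1_{\{\tau<1\}}\|u_\tau\|_q^q]=1$, we obtain
$$\lambda(v)>\E\big[1_{\{\tau<1\}}\cE_m(u_\tau)\big]\geq\lambda(V)\,\E\big[1_{\{\tau<1\}}\|u_\tau\|_q^2\big]
\geq\lambda(V)(V/v)^{2/q-1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for integer $s$]
Let first $n=1$. The open set where $(u,u',\dots,u^{(m-1)})\neq0$ differs from $\{u\neq0\}$ by a
null set. Let $J_i$ be its components, $v_i=\gamma(J_i)$ and $u_i=u1_{J_i}\in H^m$. We have
$\sum_iv_i\le V$. By \eqref{stirling}, Proposition \ref{interval}, Lemma \ref{halflines} and
H\"older's inequality,
$$\cE_m(u)\geq\sum_i\lambda(v_i)\|u_i\|_q^2\geq\lambda(V)\sum_i(v_i/V)^{1-2/q}\|u_i\|_q^2
\geq\lambda(V)\|u\|_q^2 .$$
If $u\not\equiv0$, equality requires a single component, which is a half-line of measure $V$.
For $n\geq2$, \eqref{mainineq} now follows from Lemma \ref{needles} with $E=\{u\neq0\}$ and
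Corollary \ref{restrict}.

It remains to show that equality forces $u$ to depend on one variable. In case of equality, the
terms $j=1,2$ of \eqref{stirling} lose nothing on restriction to $\ell$. That is,
$|\nabla u\cdot\xi|=|\nabla u|$ and $|D^2u[\xi,\xi]|=|D^2u|$ along $\ell$, almost surely. Put
$\theta=\nabla u/|\nabla u|$ on $A=\{\nabla u\neq0\}$. It follows that $D^2u=k\,\theta\otimes\theta$
a.e.\ in $A$, for a scalar function $k\in L^2(A,\gamma)$.

If $\phi$ is a smooth function on the sphere, the chain rule shows that
$w_\phi=|\nabla u|\phi(\theta)1_A$ belongs to $H^1$ and
$$\nabla w_\phi=k\,\phi(\theta)\,\theta\,1_A .$$
By approximation in $L^2$ this remains true when $\phi$ is the indicator of a Borel set $S$. We
then write $w_S$.

We claim that the measure $\theta_\#(\gamma|_A)$ is purely atomic. By compactness of the embedding
of $H^1$ in $L^2$, we have $\|w\|_2^2\le\epsilon(\eta)\|\nabla w\|_2^2$ whenever
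$\gamma(\{w\neq0\})\le\eta$, where $\epsilon(\eta)\to0$ as $\eta\to0$. Split the complement $S$ of
the atoms into Borel sets $S_i$ of mass at most $\eta$. Then
$\|w_S\|_2^2=\sum_i\|w_{S_i}\|_2^2\le\epsilon(\eta)\|D^2u\|_2^2$. So $w_S=0$, as claimed.

If $e$ is an atom, then $\nabla w_{\{e\}}$ is parallel to $e$, so $w_{\{e\}}$ is a nonzero function
of $x\cdot e$. The product of two such functions with nonparallel directions cannot vanish a.e.
Since $w_{\{e\}}w_{\{e'\}}=0$ for $e\neq e'$, all atoms are parallel. Thus $u$ depends on one variable.
\end{proof}

\subsection{Fractional orders}

Fix $0<\sigma<1$ and an integer $m\geq1$. Theorem \ref{main} only requires $m=1$; the general case
is used in Section \ref{sec:regularity}. We relax the problem so that all functions are nonnegative.

\begin{definition}[Chains]
A chain is a list $\mathbf v=(v_0,\dots,v_m)$ of nonnegative functions, with
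$v_0,\dots,v_{m-1}\in H^1$ and $v_m\in H^\sigma$, such that $|\nabla v_{j-1}|\le v_j$ a.e.\ for
$1\le j\le m$. It is carried by a set $E$ if all the $v_j$ vanish a.e.\ outside $E$.
\end{definition}

If $u\in H^{m+\sigma}$, then $(|u|,|\nabla u|,\dots,|D^mu|)$ is a chain carried by $\{u\neq0\}$.
Let $\cI g(x)=\int_{-\infty}^xg(t)\,dt$. By \eqref{poincare}, $\cI$ is bounded on
$L^2((a,\infty),\gamma)$. Define
$$\kappa(V)=\min\big\{\cN(g):g\in\widetilde H^\sigma((a,\infty)),~\|\cI^mg\|_q=1\big\}.$$
By compactness the minimum is attained, and $\kappa$ is lower semicontinuous in $V$. By \eqref{EN},
\begin{equation}\label{kappalambda}
\kappa(V)=\lambda_{1+\sigma,q}(V)\qquad\hbox{if}~m=1 .
\end{equation}

\begin{lemma}[Tilting across a gap]\label{gap}
Let $\mathbf v=\mathbf v^1+\mathbf v^2$ be the sum of two chains on $\R$, carried by sets at
positive distance, with $v_m^1\not\equiv0$ and $v_m^2\not\equiv0$. For small $t>0$, the chain on
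$\R^2$ given by
$$\mathbf w(x,y)=\mathbf v^1(x)+\mathbf v^2\big(e^{-t}x+\sqrt{1-e^{-2t}}\,y\big)$$
satisfies $\|w_0\|_q\geq\|v_0\|_q$ and $\cN(w_m)<\cN(v_m)$.
\end{lemma}

\begin{proof}
The first inequality holds because $(\alpha+\beta)^q\geq\alpha^q+\beta^q$ for $\alpha,\beta\geq0$.
For the second, put
$$g(\tau)=\langle v_m^1,e^{-\tau(\cL+1)}v_m^2\rangle,\qquad
h(t)=\langle v_m^1,(\cL+1)^\sigma e^{-t(\cL+1)}v_m^2\rangle .$$
Expanding in Hermite polynomials and using \eqref{subord}, we find
$$\cN(w_m)=\cN(v_m^1)+\cN(v_m^2)+2e^th(t),\qquad
h(t)=c_\sigma\int_0^\infty\frac{g(t)-g(t+\tau)}{\tau^{1+\sigma}}\,d\tau .$$
At $t=0$ the first expression equals $\cN(v_m)$.

The function $g$ is positive on $(0,\infty)$. By the spectral theorem,
$|g^{(j)}(\tau)|\le C_j\tau^{-j}e^{-\tau/2}$. By \eqref{gaffney}, $g$ vanishes to infinite order at
$0$. So do all its derivatives: apply inductively the bound
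$|f'(\tau)|\le2\eta^{-1}\sup|f|+\eta\sup|f''|$ on $[\tau,\tau+\eta]$, with $\eta$ a high power of
$\tau$. We may therefore differentiate under the integral and integrate by parts. This gives
$$h(0)=-c_\sigma\int_0^\infty\frac{g(\tau)}{\tau^{1+\sigma}}\,d\tau<0,\qquad
h'(0)=-(1+\sigma)c_\sigma\int_0^\infty\frac{g(\tau)}{\tau^{2+\sigma}}\,d\tau<0 .$$
Hence $e^th(t)<h(0)$ for small $t>0$.
\end{proof}

\begin{proposition}[Comparison for chains]\label{chains}
If a chain on $\R^n$ is carried by a set $E$ with $\gamma(E)\le V$, then
$$\cN(v_m)\geq\kappa(V)\|v_0\|_q^2 .$$
\end{proposition}

\begin{proof}
Let $\ell$ be given by Lemma \ref{needles}. Almost surely $\mathbf v\circ\ell$ is a chain carried
by $\ell^{-1}(E)$. By Corollary \ref{restrict} we may thus assume $n=1$, and we take
$v_0,\dots,v_{m-1}$ continuous.

\smallskip\noindent\textbf{Step 1. One interval.}
If $E=(a,\infty)$, then $v_0\le\cI^mv_m$ and the claim follows from the definition of $\kappa$. If
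$E$ is any interval, enlarge it to have measure $V$ and take $T_i,p_i$ from Lemma \ref{cut}. The
map $w\mapsto(\sqrt{p_i}\,w\circ T_i)_i$ preserves the $L^2$ norm and does not increase the
Dirichlet integral. Each $\mathbf v\circ T_i$ is a chain carried by $(a,\infty)$. By Lemma
\ref{heinz} and Jensen's inequality,
$$\cN(v_m)\geq\sum_ip_i\,\cN(v_m\circ T_i)\geq\kappa(V)\sum_ip_i\|v_0\circ T_i\|_q^2
\geq\kappa(V)\|v_0\|_q^2 .$$

\smallskip\noindent\textbf{Step 2. Finitely many intervals.}
Fix $N$. Consider the chains with $\|v_0\|_q=1$ that are carried by a union of at most $N$
intervals, of total measure at most $V$. Let $\mu$ be the infimum of $\cN(v_m)$ in this class. By
\eqref{poincare}, a minimizing sequence is bounded in $(H^1)^m\times H^\sigma$. Along a subsequence
it converges weakly there and strongly in $L^2$, and the endpoints converge in $[-\infty,\infty]$.
The constraints $|v_{j-1}'|\le v_j$ are convex and closed. So there is a minimizer $\mathbf v$.

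Merge the intervals whose closures meet. If $v_m=0$ on one of the resulting intervals, then the
whole chain vanishes there and we discard that interval. Suppose that at least two remain. Split
$\mathbf v=\mathbf v^1+\mathbf v^2$ at a gap and take $\mathbf w$ from Lemma \ref{gap}. This chain
is carried by a union of at most $N$ strips or half-planes, of total measure at most $V$. Every line
meets that union in at most $N$ intervals. Lemma \ref{needles} and Corollary \ref{restrict} therefore give
$$\cN(w_m)\geq\mu\|w_0\|_q^2\geq\mu=\cN(v_m),$$
contrary to Lemma \ref{gap}. So only one interval remains, and $\mu\geq\kappa(V)$ by Step 1.

\smallskip\noindent\textbf{Step 3. General sets.}
Take $\phi_k\in C_c^\infty(\R)$ converging to $v_m$ in $H^\sigma$ and a.e. Take positive
$\e_k\to0$ with $\|\phi_k-v_m\|_2/\e_k\to0$. Set $v_m^k=(\phi_k-\e_k)_+$. By \eqref{kernel},
$\cN(v_m^k)\le\cN(\phi_k)$. By Chebyshev's inequality, $\gamma(\{\phi_k\geq\e_k\}\setminus E)\to0$.

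Let $O$ be the open set $\bigcup_{j<m}\{v_j>0\}$. Choose a finite union $E_k$ of open intervals,
with $\gamma(E_k)\le V+o(1)$, that contains the compact set $\{\phi_k\geq\e_k\}$ and the first $k$
components of $O$. For $j=m,\dots,1$ define
$$v_{j-1}^k(x)=\inf_{z\notin E_k}\Big|\int_z^xv_j^k(t)\,dt\Big| .$$
These functions form a chain carried by $E_k$. If $x$ lies in a component $J$ of $O$ and $k$ is
large, then
$$v_{j-1}^k(x)\geq\min_{z\in\partial J}\Big|\int_z^xv_j^k\,dt\Big|,\qquad
v_{j-1}(x)\le\min_{z\in\partial J}\Big|\int_z^xv_j\,dt\Big| .$$
Fatou's lemma and downward induction on $j$ give $\liminf_kv_0^k\geq v_0$. We conclude by Step 2,
Fatou's lemma and the lower semicontinuity of $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $1<s<2$]
Take $m=1$ and $\sigma=s-1$. By \eqref{EN}, \eqref{kernel}, Proposition \ref{chains} and
\eqref{kappalambda},
$$\cE_s(u)=\cN(\nabla u)\geq\cN(|\nabla u|)\geq\lambda_{s,q}(V)\|u\|_q^2 .$$
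Suppose that equality holds and $u\not\equiv0$. Then $\nabla u=|\nabla u|e$ for a constant unit
vector $e$. Hence $u=f(x\cdot e)$ with $f$ continuous and nondecreasing, and $\{f=0\}$ is an
interval of measure at least $1-V$. If this interval were bounded, Lemma \ref{gap} applied to
$(|f|,f')$ would produce a chain on $\R^2$ violating Proposition \ref{chains}. So $\{f\neq0\}$ is a
half-line.

If its measure were less than $V$, we could take $\zeta\in C_c^\infty(\R)$, $\zeta\geq0$,
$\zeta\not\equiv0$, supported in a short interval inside $\{f=0\}$. Then $(|f|,f'+\e\zeta)$ is a
chain carried by a set of measure at most $V$. By \eqref{kernel},
$$\cN(f'+\e\zeta)=\cN(f')-2\e\iint f'(x)\zeta(y)K(x,y)\,d\gamma(x)\,d\gamma(y)+\e^2\cN(\zeta)<\cN(f')$$
for small $\e>0$. This again contradicts Proposition \ref{chains}.
\end{proof}

\begin{remark}
By Corollary \ref{restrict}, for every real $s>2$ inequality \eqref{mainineq} holds in all
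dimensions if it holds on the line. We have not proved it on the line for noninteger $s>2$.
\end{remark}

\section{Regularity estimates}\label{sec:regularity}

The comparison result yields estimates for \eqref{problem} whose constants do not depend on the
dimension and are optimal among sets of a given measure.

\begin{theorem}[Sharp estimates for solutions]\label{regularity}
Let $s$ be as in Theorem \ref{main}, $\gamma(\Omega)=V$, $2\le p\le\infty$ and $1/p+1/q=1$. If
$f\in L^p(\Omega,\gamma)$, then the weak solution to \eqref{problem} satisfies
$$\|u\|_q\le\lambda_{s,q}(V)^{-1}\|f\|_p,\qquad\|\cL^{s/2}u\|_2^2\le\lambda_{s,q}(V)^{-1}\|f\|_p^2 .$$
Both constants are attained when $\Omega=\Omega^\star$. In particular, if $\psi$ solves
\eqref{problem} in $\Omega^\star$ with datum $1$, then the Saint-Venant inequality
\begin{equation}\label{SV}
\int_\Omega|u|\,d\gamma\le\|f\|_\infty\int_{\Omega^\star}\psi\,d\gamma
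\end{equation}
holds.
\end{theorem}

\begin{proof}
Both estimates follow from
$\lambda_{s,q}(V)\|u\|_q^2\le\cE_s(u)=\int fu\,d\gamma\le\|f\|_p\|u\|_q$. By \eqref{EL}, they are
equalities for a minimizer on $\Omega^\star$.

For \eqref{SV} take $q=1$. There is a nonnegative minimizer on $(a,\infty)$. For $1<s<2$ we have
seen that minimizers are monotone. For integer $s$, truncation shows that
$\Lambda_{s,1}((a,d))\to\lambda_{s,1}(V)$ as $d\to\infty$. The minimizers on $(a,d)$ can be taken
nonnegative, by Step 1 of Proposition \ref{interval}, and we pass to the limit. By Theorem
\ref{main}, a nonnegative minimizer is positive a.e.\ in $(a,\infty)$. If it has integral $1$, then
\eqref{EL} identifies it with $\lambda_{s,1}(V)\psi$. Hence $\int\psi\,d\gamma=\lambda_{s,1}(V)^{-1}$.
\end{proof}

Higher order Gaussian Sobolev inequalities are reduced to one dimensional ones, up to constants, in
\cite{CPS}. For the following norms the reduction loses nothing.

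\begin{theorem}[Sobolev inequalities of arbitrary order]\label{sobolev}
Let $\Omega$ be open, $\gamma(\Omega)=V$, $m\geq1$ and $u\in C_c^\infty(\Omega)$.
\begin{enumerate}[$(i)$]
\item If $0<\sigma<1$ and $1\le q\le2$, then
$\|u\|_q\le\kappa(V)^{-1/2}\|(\cL+1)^{\sigma/2}D^mu\|_2$.
\item If $1\le q\le p<\infty$, then $\|u\|_q\le C\|D^mu\|_p$, where $C$ is the norm of $\cI^m$ from
$L^p((a,\infty),\gamma)$ to $L^q((a,\infty),\gamma)$.
\end{enumerate}
Neither constant can be lowered when $\Omega=\Omega^\star$.
\end{theorem}

\begin{proof}
Part $(i)$ follows from Proposition \ref{chains} for $v_j=|D^ju|$ and from \eqref{kernel}. For
$(ii)$, let first $n=1$. Apply Lemma \ref{cut} to every component of $\Omega$. The weights $p_i$ of
all the resulting maps $T_i$ add up to $1$. Put $g_i=(|u^{(m)}|\circ T_i)1_{(a,\infty)}$. All
derivatives of $u$ vanish at $T_i(a)$ and $T_i$ is $1$-Lipschitz, so $|u|\circ T_i\le\cI^mg_i$ on
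$(a,\infty)$. Therefore
$$\|u\|_q^q\le C^q\sum_ip_i\|g_i\|_p^q\le C^q\Big(\sum_ip_i\|g_i\|_p^p\Big)^{q/p}=C^q\|u^{(m)}\|_p^q .$$
For $n\geq2$, apply this to $u\circ\ell$, with $\ell$ from Lemma \ref{needles} for $E=\Omega$, and
average using Jensen's inequality. Optimality follows by approximating functions of the form
$(\cI^mg)(x_1)$ by elements of $C_c^\infty(\Omega^\star)$.
\end{proof}

For $1<s\le2$ the Gaussian half-line is extremal even if the measure is allowed to vary.

\begin{corollary}[Uniformly log-concave measures]
Let $\nu=e^{-W}dx$ be a probability measure on $\R^n$, with $W$ smooth and $D^2W\geq I$. Let
$\cL_\nu=-\Delta+\nabla W\cdot\nabla$. If $1<s\le2$, $1\le q\le2$, $\Omega$ is open,
$\nu(\Omega)\le V$ and $u\in C_c^\infty(\Omega)$, then
$$\|\cL_\nu^{s/2}u\|_{L^2(\nu)}^2\geq\lambda_{s,q}(V)\|u\|_{L^q(\nu)}^2 .$$
\end{corollary}

\begin{proof}
By Caffarelli's theorem \cite{Caffarelli} there is a $1$-Lipschitz map $T$ with $T_\#\gamma=\nu$.
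Bochner's formula gives $\int(|D^2f|^2+|\nabla f|^2)\,d\nu\le\int(\cL_\nu f)^2d\nu$ on the domain of
$\cL_\nu$, and $\cL_\nu\geq I$ on functions with mean zero. So Lemma \ref{heinz} applies to
$f\mapsto(\nabla\cL_\nu^{-1/2}f)\circ T$, with $A_1=\cL_\nu$ and $A_2=\cL+1$. For $s=1+\sigma<2$ it
yields $\cN(\nabla u\circ T)\le\|\cL_\nu^{s/2}u\|_{L^2(\nu)}^2$. Now use Proposition \ref{chains} for
the chain $(|u|\circ T,|\nabla u|\circ T)$, which is carried by $T^{-1}(\Omega)$. The case $s=2$
follows by letting $s\uparrow2$, since compactness and Fatou's lemma give
$\liminf_{s\uparrow2}\lambda_{s,q}(V)\geq\lambda_{2,q}(V)$.
\end{proof}

\section{Appendix: The second variation under a tilt}

We prove the expansion used in Proposition \ref{interval}, and keep the notation
$J,u,\mu,\chi,u_1,u_2,P,\omega,B$ of that proof.

\begin{lemma}[Tilting a strip]\label{tilt}
Let $\zeta\in C_c^\infty(J)$. For small $\e>0$ there is $U_\e\in H^m(\R^2,\gamma)$, vanishing outside
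a convex set of measure at most $\gamma(J)$, such that
$$\cE_m(U_\e)-\mu\|U_\e\|_q^2\le-\e^2B(u_1'-\zeta,\,u_2'+\zeta)+o(\e^2).$$
\end{lemma}

\begin{proof}
\textbf{Step 1. The competitor and its support.}
Choose $\eta>0$ so that $\chi'$ and $\zeta$ are supported in $[c+\eta,d-\eta]$, and let
$J'=[c+\eta/2,d-\eta/2]$. Put $R=\e^{-1/2}$, $\bar x=x\cos\e+y\sin\e$ and
$$U(x,y)=u_1(x)+u_2(\bar x)+\e y\zeta(x),\qquad U_\e=\vartheta(|y|-R)\,U,$$
where $\vartheta$ is smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. If $\e$ is
small, $x\in\overline J$ and $|y|\le R+1$, then $|\bar x-x|<\eta/4$. Since $\bar x$ increases with
$x$, the function $U_\e$ vanishes outside the convex set
$$D=\{x>c,~\bar x<d,~|y|<R+1\}.$$
We have $\gamma(D)=\int_{|y|<R+1}r\,d\gamma$, where $r(y)=\Phi(c)-\Phi\big((d-y\sin\e)/\cos\e\big)$,
and $\int_\R r\,d\gamma=\gamma(J)$. There is $\delta>0$, independent of $\e$, such that
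$r\geq\gamma(J)/2$ for $|y|\le\delta/\e$. Moreover $r\geq-1$ and $\Phi(\delta/\e)=o(\Phi(R+1))$.
Hence $\int_{|y|\geq R+1}r\,d\gamma>0$ and $\gamma(D)\le\gamma(J)$.

The derivatives of $U$ up to order $m$ are bounded by $C(1+|y|)$. So the region $|y|>R$ contributes
$o(\e^2)$ to all the integrals below, and we may replace $U_\e$ by $U$.

\smallskip\noindent\textbf{Step 2. The energy.}
For $f\in C^\infty(J)$, on $J'\times[-R,R]$ we have
\begin{equation}\label{taylor}
f(\bar x)=f+\e yf'+\frac{\e^2}2(y^2f''-xf')+O\big(\e^3(1+|y|)^3\big),
\end{equation}
and this expansion can be differentiated. The Gaussian average of $y^2f''-xf'$ in $y$ is $-\cL f$.
By rotation invariance $u_2(\bar x)$ has energy $\cE_m(u_2)$. For $|y|\le R$, the cross terms in
\eqref{stirling} vanish unless $x\in J'$. Thus \eqref{taylor} applies to them, and integration by
parts produces no boundary terms. Using $(\cL^mf)'=Pf'$ and $\cL^m(y\zeta)=yP\zeta$, we obtain
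\begin{equation}\label{energy}
\cE_m(U)=\mu+\e^2\int_J\big(-u_1'Pu_2'+2u_2'P\zeta+\zeta P\zeta\big)\,d\gamma+o(\e^2).
\end{equation}

\smallskip\noindent\textbf{Step 3. The $L^q$ norm.}
Let $\Theta=\chi u^q$. By rotation invariance,
$$\|U\|_q^q-1=\int\big(|U|^q-u(x)^q-\Theta(\bar x)+\Theta(x)\big)\,d\gamma .$$
For $|y|\le R$ the integrand vanishes unless $x\in J'$, and there $U$ is bounded away from zero.
By \eqref{taylor},
$$\|U\|_q^q-1=\frac{\e^2}2\int_J\Big(q(q-1)u^{q-2}(u_2'+\zeta)^2-qu^{q-1}\cL u_2+\cL\Theta\Big)d\gamma+o(\e^2),$$
where the integrand is zero in $J\setminus J'$. Each of its three terms is integrable. Since
$\Theta'$ and $u_2'$ vanish at $c$ and $d$, we have $\int_J\cL\Theta\,d\gamma=0$ and
$\mu\int_Ju^{q-1}\cL u_2\,d\gamma=\int_J\omega u'u_2'\,d\gamma$. By convexity of $t\mapsto t^{2/q}$,
\begin{equation}\label{norm}
\mu\|U\|_q^2\geq\mu+\frac{2\mu}q\big(\|U\|_q^q-1\big)
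=\mu+\e^2\int_J\omega\big(-u_1'u_2'+2u_2'\zeta+\zeta^2\big)\,d\gamma+o(\e^2).
\end{equation}

\smallskip\noindent\textbf{Step 4. Conclusion.}
Subtracting \eqref{norm} from \eqref{energy}, we find as coefficient of $\e^2$ the number
$$-B(u_1',u_2')+2B(u_2',\zeta)+B(\zeta,\zeta).$$
By \eqref{linearized}, $B(u_1'+u_2',\zeta)=0$. So this number equals $-B(u_1'-\zeta,u_2'+\zeta)$.
\end{proof}

\end{document}
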